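\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\oh}{\mathsf{oh}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{A quasi-polynomial approximation scheme\\ for Asymmetric TSP on minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a quasi-polynomial-time approximation scheme for the asymmetric traveling salesman problem on every class of graphs that excludes a fixed minor. For arbitrary non-negative arc costs, our randomized algorithm finds a $(1+\eps)$-approximate tour in time $2^{\poly(\log n/\eps)}$. The best published guarantee for these classes is the one known for all graphs, which is about $12.26$ [Hajiaghayi and Yun, 2026]. The algorithm needs no embedding, and it also applies when only a given subset of the vertices has to be visited.

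It follows that the class of all graphs is the only minor-closed class on which ATSP is APX-hard, unless NP has randomized quasi-polynomial-time algorithms.
\end{abstract}

\section{Introduction}

In the Asymmetric Traveling Salesman Problem (ATSP) we are given a directed graph $G=(V,A)$ with non-negative arc costs $c$, and we look for a cheapest closed walk that visits every vertex. In \emph{Subset ATSP} the walk only has to visit a given set of \emph{sites}. We say that $G$ is \emph{$K_h$-minor-free} if its underlying undirected graph is.

A long line of work asks how much the topology of $G$ helps. After Asadpour et al.~\cite{AGMOS} obtained an $O(\log n/\log\log n)$-approximation for all $n$-vertex graphs, Oveis Gharan and Saberi \cite{OS} obtained a constant factor for bounded orientable genus. Erickson and Sidiropoulos \cite{ES} achieved $O(\log g/\log\log g)$ on every surface of genus $g$, and Marx, Salmasi, and Sidiropoulos \cite{MSS} achieved a constant factor in the presence of apices and vortices. Svensson, Tarnawski, and V\'egh \cite{STV} then gave a constant factor for all graphs, which has since been lowered to about $12.26$ \cite{TV,Vygen,HY}. The recent construction of strong thin trees \cite{OAI} gives another route to a constant. We know of no published algorithm that does better on minor-free graphs than on general ones.

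For symmetric costs the situation is very different. There, approximation schemes are known for planar graphs \cite{AGKKW} and for all minor-free graphs, first in quasi-polynomial time \cite{Grigni,GS}, and later in polynomial time \cite{DHK11,BLW,Le}. We show that an excluded minor also yields an approximation scheme in the asymmetric case.

\begin{theorem}\label{thm:main}
For every fixed $h$ there is a randomized algorithm which, given $\eps>0$ and an instance of Subset ATSP on an $n$-vertex $K_h$-minor-free graph, outputs with high probability a tour of cost at most $(1+\eps)\OPT$. Its running time is $2^{\poly(\log n/\eps)}$, plus a polynomial in the length of the input.
\end{theorem}

The theorem covers surfaces of bounded genus, the nearly-embeddable graphs of \cite{MSS}, and their clique-sums. On general graphs it is NP-hard to approximate ATSP within any factor below $75/74$ \cite{KLS}. We therefore obtain the following dichotomy.

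\begin{corollary}
Suppose that NP does not have randomized quasi-polynomial-time algorithms. Then ATSP is APX-hard on a minor-closed class of graphs if and only if the class contains all graphs.
\end{corollary}

We remark that the degree of the polynomial in the exponent depends on $h$, and that we do not obtain a polynomial running time. Our guarantee is relative to the optimal tour, so it says nothing about the integrality gap of the Held--Karp relaxation.

\subsection{An overview of the algorithm}

\paragraph{Why portals are not enough.}
Approximation schemes in the style of Arora \cite{Arora} divide the instance along a separator, and reroute the tour through a few portals. With asymmetric costs, the only way back from a portal may be as long as the whole tour. Such a return trip is affordable only if many crossings share it, and this depends on the shape of the separator. Moreover, we have no analogue of a light spanner, so we do not know in advance where the tour can run.

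\paragraph{Many tours for the price of one.}
We replace the separator by a wide collar, and the tour by $N=\poly(\log n/\eps)$ copies of it, which we call \emph{colors}. Suppose that the tour has been cut into pieces that are much narrower than the collar, and that all pieces end at a few \emph{hubs}. Each color distributes the pieces among the subproblems according to its own thresholds inside the collar. It does not know which subproblem visits the vertices next to these thresholds, so it gives up on them. Different colors give up on different vertices. Hence the average of the colors is almost feasible for the Held--Karp relaxation. Since the colors agree outside the collars, almost all of its cost lies in one connected integral subgraph. Such a solution can be rounded with almost no loss, by a method of Friggstad, Salavatipour, and Svitkina \cite{FSS}.

\paragraph{How can we cut a tour into narrow pieces?}
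This is the main technical step. We build a random hierarchy of directed balls. The cut-packing idea of Cohen-Addad, Le, Pilipczuk, and Pilipczuk \cite{CLPP} turns the hierarchy into a metric that depends on only a few balls. A subwalk that is wide in this metric either has a cheap detour to a hub, or visits $h$ disjoint balls among these few. If many subwalks visit the same $h$ balls, then a single short directed walk meets a large fraction of them, since otherwise we find a $K_{h,h}$ minor. We place hubs along this walk. The subwalks that meet it early and late provide the return trips for those that meet it in between. Directed paths play a related role in the separators of Thorup \cite{Thorup}.

\paragraph{Keeping the subproblems small.}
A subproblem consists of open walks between $T$ terminals, and return trips may have to pass through the rest of the tour. We model this by auxiliary arcs, whose lengths come from a fixed point argument. In this way a split creates only $T/200+\poly(\log n/\eps)$ new terminals, and $T$ stays polylogarithmic throughout the recursion.

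\subsection{Preliminaries}

We fix $h\ge 2$, and let all constants depend on it. We may assume that $n$ is large and $1/n\le\eps\le1$, because the problem can be solved exactly in time $2^{O(n)}$. All numerical parameters below lie between $n^{-O(1)}$ and $n^{O(1)}$.

Let $M$ be the largest roundtrip distance between two sites, so that $M\le\OPT\le nM$. The case $M=0$ is trivial. Otherwise, we delete the arcs of cost above $nM$, and replace each $c(a)$ by $\lfloor c(a)n^2/(\eps M)\rfloor+1$. Some optimal tour has at most $n^2$ arcs, so this loses a factor of at most $1+\eps$. From now on the costs are positive integers, and $\OPT\le 2n^4$.

A \emph{flow} is any non-negative function $f$ on the arcs, and $\partial f(v)$ is its inflow minus its outflow at $v$. A \emph{circulation} has $\partial f=0$. We write $\delta^+(X)$ for the set of arcs leaving $X$. Walks are directed, and we identify a walk with the flow that counts its arcs. The occurrences of vertices and arcs on a walk are its \emph{positions} and \emph{steps}. Connectivity refers to the underlying undirected graph unless we say otherwise. A probability measure $w$ on $V$ is \emph{spread} if no vertex has measure above $1/100$.

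Our procedures interleave coin flips with \emph{guesses}. A guess is a short string, whose correct value may depend on an unknown solution and on earlier coin flips. The final algorithm tries all values. Success probabilities refer to the branch in which all guesses are correct.

We use the following four results.

\begin{theorem}[Demaine, Hajiaghayi, and Kawarabayashi \cite{DHK05}]\label{thm:dhk}
For every $k\ge2$, the edges of a $K_h$-minor-free graph can be partitioned in polynomial time into $k$ classes, so that deleting any one class leaves a graph of treewidth $O(k)$.
\end{theorem}

\begin{theorem}[Bernstein, Nanongkai, and Wulff-Nilsen \cite{BNW}]\label{thm:ldd}
Given a directed graph with non-negative integer lengths and $\Delta\ge1$, we can sample in polynomial time a set of arcs with the following properties. An arc of length $x$ is sampled with probability $O(x\log^2n/\Delta+n^{-10})$. Any two vertices that remain strongly connected after the sampled arcs are deleted are within distance $\Delta$ of each other in the original graph.
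\end{theorem}

\begin{theorem}[Padded decompositions \cite{Bartal,CKR}]\label{thm:padded}
Given an $n$-point pseudometric, $\Delta>0$, and $r>0$, we can sample in polynomial time a partition into sets of diameter at most $\Delta$, which splits each ball of radius $r$ with probability $O(r\log n/\Delta)$.
\end{theorem}

\begin{theorem}[Frank \cite{Frank}, Jackson \cite{Jackson}]\label{thm:splitting}
In an Eulerian directed multigraph, for every arc $v\to u'$ there is an arc $u\to v$ such that replacing the two by $u\to u'$ preserves the arc-connectivity between all pairs of vertices other than $v$.
\end{theorem}

\subsection{Organization}
Section \ref{sec:overhead} introduces a measure for the cost of adding a flow to a subproblem. Section \ref{sec:balls} constructs the hierarchy of balls, and Section \ref{sec:metric} derives a metric from it. Section \ref{sec:pieces} cuts walks into pieces that are narrow in this metric. Section \ref{sec:colors} defines the colored subproblems and rounds their solutions, and Section \ref{sec:split} shows how to split one. Section \ref{sec:algorithm} proves Theorem \ref{thm:main}.

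\section{The overhead of a flow}\label{sec:overhead}

A \emph{family} is a non-empty multiset $\cW$ of walks in $G$, each with at least one arc, of total cost $C\le n^5$. The endpoints of the walks are its \emph{terminals}. We write $S$ for the set of terminals, $T=|S|$, and $F$ for the sum of the walks. The \emph{endpoint graph} of $\cW$ has one arc $s\to t$ for each walk from $s$ to $t$.

Think of $\cW$ as a part of a tour. If we add a flow to $F$, then we have to restore the balance. It is enough to reach a multiple of $\partial F$, since the rest of the tour can be scaled by the same factor.

\begin{definition}[Overhead]
For $b\in\mathbb{R}^V$, let $\|b\|$ be the least $\alpha\ge0$ for which there is a flow $g$ with
\[
\partial g=\alpha\,\partial F-b\qquad\text{and}\qquad c(g)\le2\alpha C,
\]
or $\infty$ if there is no such $\alpha$. The \emph{overhead} of a flow $f$ (w.r.t.~$\cW$) is $\oh(f)=\|\partial f\|+c(f)/C$.
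\end{definition}

Both functions are subadditive and positively homogeneous. A flow $g$ as above exists for every $\alpha\ge\|b\|$, because we can add multiples of $F$.

\begin{lemma}\label{lem:basic}
Every flow $f$ satisfies $\|-\partial f\|\le c(f)/C$. The function $\oh$ is monotone, and $\oh(F)\le2$.
\end{lemma}
\begin{proof}
For the first claim take $\alpha=c(f)/C$ and $g=f+\alpha F$. If $f'\le f$, then $\partial f'=\partial f-\partial(f-f')$, so $\|\partial f'\|\le\|\partial f\|+c(f-f')/C$. This is monotonicity. Finally, $g=0$ shows that $\|\partial F\|\le1$.
\end{proof}

\paragraph{Return arcs and ports.}
Ignore the loops and the directions of the endpoint graph. We split its edges into $O(\log n)$ \emph{tiers}, so that every component of every tier has conductance at least $\phi=\Omega(1/\log n)$. To do so, repeatedly delete a cut of conductance below $\phi$ from a component, and charge it to the side of smaller volume. Each end of an edge is charged $O(\log n)$ times, so for a suitable $\phi$ at most half of the edges are deleted. The surviving edges form the first tier, and we recurse on the deleted ones. Parallel edges end up in the same tier.

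A \emph{port} is a pair $(i,s)$ such that $s$ has positive degree in tier $i$, and this degree is its \emph{capacity}. There are $O(T\log n)$ ports. We obtain $\hG$ from $G$ by adding a \emph{return arc} $t\to s$ of cost zero whenever $s\ne t$ and some walk of $\cW$ leads from $s$ to $t$. If that walk belongs to tier $i$, then the return arc \emph{uses} the ports $(i,s)$ and $(i,t)$. A flow in $\hG$ is \emph{$\alpha$-light} if its cost is at most $\alpha C$, and its total use of each port is at most $\alpha$ times the capacity.

\begin{lemma}\label{lem:ports}
If $R$ is an $\alpha$-light flow in $\hG$, then $\|-\partial R\|=O(\alpha\log n)$.
\end{lemma}
\begin{proof}
The part of $R$ in $G$ contributes at most $\alpha$, by Lemma \ref{lem:basic}. In each component of each tier, the return arcs define demands that sum to zero and are bounded by $\alpha$ times the degrees. By the max-flow min-cut theorem, these demands can be routed in the undirected component with congestion $\alpha/\phi$. Hence the return arcs contribute a vector $\partial f-\partial f'$ with flows $f,f'\le(\alpha/\phi)F$, and Lemma \ref{lem:basic} applies.
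\end{proof}

\paragraph{Prices.}
Let $\pi$ be a probability vector on the ports. It defines lengths $\ell$ on $\hG$ as follows. An arc $a$ of $G$ has length $c(a)/C$. The length of a return arc is the sum of $\pi(p)/\mathrm{capacity}(p)$ over its two ports $p$. If we close every open walk of $\cW$ by its return arc, then we get closed walks of total length at most $2$. We write $\varrho(u,v)$ for the roundtrip distance between $u$ and $v$ in $(\hG,\ell)$.

The next lemma converts bounds on length into bounds on congestion, in the spirit of R\"acke \cite{Racke}. A \emph{task} has a non-negative \emph{rate} that depends continuously on $\pi$, and finitely many \emph{options}, each with an associated flow in $\hG$. Every option is \emph{admissible} on a closed set of vectors $\pi$, and for every $\pi$ some option is admissible.

\begin{lemma}[Choosing prices]\label{lem:prices}
Consider finitely many tasks. Suppose that for every $\pi$ and every choice of admissible options, the sum of the associated flows, weighted by the rates, has length at most $\alpha$. Then there are a vector $\pi$, and a distribution over the admissible options of each task, for which the expectation of this sum is $\alpha$-light.
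\end{lemma}
\begin{proof}
If there are no ports, there is nothing to prove. Otherwise, for a tuple $\sigma$ of distributions over options, let $R(\pi,\sigma)$ be the expected sum. Map $(\pi,\sigma)$ to the set of all $(\pi',\sigma')$ such that $\pi'$ maximizes the length of $R(\pi,\sigma)$, and $\sigma'$ is supported on options admissible for $\pi$. This map has non-empty convex values and a closed graph. By Kakutani's theorem it has a fixed point. There, the length of $R$ equals $c(R)/C$ plus the largest ratio between the use and the capacity of a port, and it is at most $\alpha$.
\end{proof}

Our first application finds a region in which a few given walks can be duplicated.

\begin{lemma}[Isolating a region]\label{lem:region}
Let $\cE\subseteq\cW$, let $0<\theta<1$, and let $w$ be a probability measure on $V$. Given $w$ and $\theta$, and guessing $O(T^2\log n)$ bits, we can sample in polynomial time a partition $(Y^-,Z,Y^+)$ of $V$ with $w(Y^-),w(Y^+)\le1/2$, such that the following holds with probability at least $1/2$.
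\begin{enumerate}
\item[(a)] Only $O(\log^2n/\theta)$ steps of $\cW$ join different parts.
\item[(b)] Suppose that $w(Z)>1/2$, and take from each walk of $\cE$ the subwalk between its first and last visits to $Z$. The sum of these subwalks has overhead $O(|\cE|\,\theta\log n+c(\cE)/C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For every $W\in\cE$ and $z\in V$ we create a task of rate $w(z)$. An option is a possibly empty subwalk of $W$, and its flow is a path in $\hG$ from the end of the subwalk to its start. The option is admissible if this path has length at most $2\theta$, and $\varrho(z,v)\ge\theta$ for all positions $v$ of $W$ outside the subwalk. The first and last positions with $\varrho(z,v)<\theta$ give an admissible option. Apply Lemma \ref{lem:prices} with $\alpha=2|\cE|\theta$. Let $R$ and $f$ be the expected weighted sums of the paths and of the subwalks. Since $\partial f=-\partial R$, Lemma \ref{lem:ports} gives $\oh(f)\le O(\alpha\log n)+c(\cE)/C$.

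We guess $C$ and the return arcs, with their lengths rounded up to multiples of $1/C$. The closed walks obtained from $\cW$ now have total length at most $3$. Apply Theorem \ref{thm:ldd} to $\hG$, with all lengths multiplied by $C$ and $\Delta=\theta C/3$. (If $\Delta<1$, delete all arcs.) Order the remaining strong components topologically. Let $Z$ be a $w$-median component, and let $Y^-$ and $Y^+$ be the unions of the earlier and the later ones.

With probability at least $1/2$, the closed walks use deleted arcs $O(\log^2n/\theta)$ times. A closed walk moves forward between the three parts at most twice as often as it moves backward, which gives (a). For $z\in Z$, every admissible subwalk contains all visits to $Z$. So the sum in (b) is at most $2f$.
\end{proof}

\section{Ball decompositions}\label{sec:balls}

In this section the arcs of $G$ have lengths $\ell=c/C$. We are also given an integer $J\ge2$, and at most $n^2$ \emph{links}. A link is a directed path $P$ of $G$ together with a number $\lambda(P)\ge\max\{\ell(P),1/C\}$. Let $\Gamma$ be obtained from $G$ by adding arcs of length $\lambda(P)$ between all ordered pairs of vertices of each link $P$.

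A \emph{hierarchy} is a rooted tree of vertex sets, called \emph{cells}. The root is $V$, the leaves are singletons, and the children of a cell form an ordered partition of it. Each cell $X$ has a \emph{scale} $\theta(X)$. The root has scale $8$, and the scale of a child is equal to that of its parent or to half of it. An arc between two different children of $X$ is a \emph{tick} of $X$. A tick that goes backward in the order is also a \emph{joint} of $X$. A link \emph{breaks} at $X$ if it lies in $X$ but in no child of $X$.

\begin{lemma}\label{lem:balls}
We can sample in polynomial time a hierarchy with the following properties.
\begin{enumerate}
\item[(B1)] The depth is $O(\log n)$, and cells with more than one vertex have scale at least $1/C$. If $\theta(X)<8$, then any two vertices of $X$ have roundtrip distance at most $\theta(X)$ in $\Gamma$.
\item[(B2)] Every cell $X\ne V$ has a \emph{center}. Each vertex of $X$ is joined to the center by a connected subgraph of $G[X]$ that is a union of at most $J$ directed paths of length at most $\theta(X)$.
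\item[(B3)] For every $\theta>0$, an arc $a$ is a joint of a cell of scale at least $\theta$ with probability $O(\ell(a)\log^2n/\theta)$. A link $P$ breaks at a cell of scale above $J\lambda(P)$ with probability $O(\log^2n/J)$.
\item[(B4)] Fix walks with $n^{O(1)}$ steps in total. With high probability, every subwalk that lies in a cell $X$ and contains no joint of $X$ contains $O(\log n)$ ticks of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
We partition a cell $X$ of scale $\theta$ with $|X|>1$ by ball carving, following the distinction between light and heavy vertices in \cite{BNW}. For $X'\subseteq X$, let $\Gamma_\theta[X']$ consist of $G[X']$ and the arcs of those links $P$ that lie entirely in $X'$, now with length $\max\{\lambda(P),\theta/J\}$. A vertex is \emph{out-light} (\emph{in-light}) if its out-ball (in-ball) of radius $\theta/8$ in $\Gamma_\theta[X]$ has at most $|X|/2$ vertices.

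A \emph{phase} processes a set of pivots in uniformly random order. Each pivot has an independent exponential radius with mean $\Theta(\theta/\log n)$, capped at $\theta/8$. If the pivot belongs to the set $X'$ of vertices that are still unassigned, then its ball in $\Gamma_\theta[X']$ becomes a child, with the pivot as its center. The first phase carves out-balls around the out-light vertices. The second carves in-balls around the in-light vertices. The third carves out-balls around all remaining vertices. The children of the third phase get scale $\theta/2$, and the others get scale $\theta$. In the order of the children, an out-ball is placed after all vertices that are still unassigned, and an in-ball before them.

A child from the first two phases has at most $|X|/2$ vertices. For any two vertices that reach the third phase, the out-ball of one meets the in-ball of the other, so their roundtrip distance is at most $\theta/2$. All arcs have length at least $1/C$, so a child with two vertices requires $\theta\ge8/C$. This proves (B1).

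A shortest path between a center and a vertex of its ball uses at most $J/8$ link arcs. If it uses an arc of a link, then the whole link lies in the ball. Replacing these arcs by their links proves (B2).

We choose the mean so that a cap takes effect with a polynomially small probability, which is negligible in (B3). In a phase of out-balls, an arc $a$ becomes a joint only if the ball that takes its tail leaves its head unassigned. Exponential variables are memoryless, so this has probability $O(\ell(a)\log n/\theta)$. Similarly, if $\theta>J\lambda(P)$, then the first ball that meets $P$ fails to contain it with probability $O(\log n/J)$. In-balls are symmetric. Summing over all depths proves (B3).

For (B4) we use a random-order argument, as in \cite{Cohen,Fineman}. Consider a phase of out-balls, condition on the past and on the radii, and fix a subwalk $W$ that is unassigned when the phase starts. Call an unprocessed, unassigned pivot \emph{live} if its current ball meets the longest unassigned prefix of $W$. Balls only shrink, so no pivot becomes live later. When a live pivot is processed, it is uniformly distributed among the live ones. It kills every live pivot whose ball first meets $W$ at the same position as its own ball, or later. With probability at least $1/2$, these are at least half of the live pivots. So the prefix shrinks $O(\log n)$ times with high probability, and this holds simultaneously for all subwalks and phases. If a subwalk has no joint of $X$, then every out-ball takes a suffix of its unassigned part, and every in-ball takes a prefix. It therefore meets $O(\log n)$ children, each in one contiguous stretch.
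\end{proof}

\section{Computing a separating metric}\label{sec:metric}

We now adapt the cut-packing argument of \cite{CLPP}: find a balanced separator that consists of cells, replace these cells by their children, and repeat.

\begin{lemma}\label{lem:metric}
Let a hierarchy from Lemma \ref{lem:balls}, a spread measure $w$, and $0<\eta\le1/2$ be given. In time $2^{\poly(\log n/\eta)}$ we can compute a set of $\poly(\log n/\eta)$ \emph{open} cells that is closed under taking parents, a set of $\poly(\log n/\eta)$ \emph{apex} vertices, and a pseudometric $d\le1$ on $V$, with the following properties. For every arc $u\to v$ we have $d(u,v)=0$ unless the arc is a tick of an open cell, and $d(u,v)\le\eta$ unless $u$ or $v$ is an apex. Moreover, $\mathbb{E}\,d(u,v)\ge1/3$ for independent $u,v\sim w$.
\end{lemma}
\begin{proof}
Let $\Delta$ be the depth of the hierarchy. We open the root, and then perform $\lceil4\Delta/\eta\rceil$ rounds. In each round we contract every unopened child of an open cell into a node. By (B2) the result is a minor of $G$. Apply Theorem \ref{thm:dhk} with $k=\lceil2/\eta\rceil$. For each edge class, exhaustive search finds $O(k)$ \emph{separator nodes} such that, after deleting the class and these nodes, every component has measure at most $1/2$. The components and the individual separator nodes form a partition of $V$, which we record. At the end of the round, each separator node is opened if it has more than one vertex, and is declared an apex otherwise.

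Let $d(u,v)$ be the fraction of the recorded partitions that separate $u$ from $v$. The ends of an arc that is not a tick of an open cell always lie in the same node. A vertex lies in a separator node with more than one vertex in at most $\Delta$ rounds. So an arc without an apex end has $d(u,v)\le1/k+\eta/2\le\eta$. Finally, two random vertices lie in the same component with probability at most $1/2$, and in the same separator node with probability at most $1/100+\eta/4$.
\end{proof}

\section{From long walks to narrow pieces}\label{sec:pieces}

Let $W=W_1W_2$ be a walk with an interior position $v$ between $W_1$ and $W_2$. Let $P=P_1P_2$ be a walk in $G$, where $P_1$ ends at $v$. To \emph{cut} $W$ at $v$ with \emph{detour} $P$ is to replace it by the two \emph{pieces} $W_1P_2$ and $P_1W_2$, and by a copy of $P$ that we call a \emph{connector}. This adds $2P$ to the total flow. In the endpoint graph it replaces an arc by an undirected walk with the same ends. The cut is \emph{exact} if $P$ is the single vertex $v$, and then there is no connector. Pieces may be cut again. A request to cut a walk at one of its ends is ignored.

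The main result of this section is the following.

\begin{lemma}[Narrow pieces]\label{lem:pieces}
Let $\cW$ be a family, let $w$ be spread, and let $0<\delta<1/2$. Given $w$ and $\delta$, and guessing $O(T^2\log n)$ bits, we can sample in time $2^{\poly(\log n/\delta)}$ a pseudometric $d\le1$ on $V$ with $\mathbb{E}_{u,v\sim w}\,d(u,v)\ge1/3$, such that the following holds with probability at least $1/2$. There are $\delta T+\poly(\log n/\delta)$ vertices called \emph{hubs}, a way to cut the walks of $\cW$ into pieces, and for each piece a set of its vertices called its \emph{core}, such that:
\begin{enumerate}
\item[(a)] The sum of the detours has overhead at most $\delta$.
\item[(b)] Every core has diameter at most $\delta$ in $d$.
\item[(c)] Every vertex of a walk $W\in\cW$ is an endpoint of a piece of $W$, or lies in the core of one.
\item[(d)] Every endpoint of a piece is a hub, or is a terminal of $\cW$ that lies in the core of that piece.
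\end{enumerate}
\end{lemma}

Only $d$ is computed; the hubs and the cuts merely have to exist. We begin with the consequence of the excluded minor on which the proof rests.

\begin{lemma}\label{lem:minor}
Let $X_1,\ldots,X_h$ be disjoint cells of scale at most $\theta$ in a hierarchy from Lemma \ref{lem:balls}. Consider $m$ walks, each of which meets all of these cells. Then one of the walks, or some directed path of length at most $\theta$, meets at least $m/(h^3J)$ of the walks.
\end{lemma}
\begin{proof}
For each walk $W$, let $B_i(W)$ be the subgraph of $G[X_i]$ given by (B2), which joins the center $z_i$ of $X_i$ to a vertex of $W$. Choose walks $W_1,\ldots,W_h$ independently and uniformly. Suppose that for all $j\ne j'$ the walk $W_{j'}$ avoids $W_j$ and all $B_i(W_j)$. Then no $z_i$ lies on a chosen walk. For all $i$ and $j$, follow an undirected path in $B_i(W_j)$ from $z_i$ until just before it first meets $W_j$. For fixed $i$, these paths form a connected subset of $X_i$ that avoids every chosen walk and is adjacent to each of them. This gives a $K_{h,h}$ minor, and hence a $K_h$ minor, which is impossible.

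So one of at most $h^3$ intersections always occurs, and one of them has probability at least $1/h^3$. Hence for some $W$, either $W$ or some $B_i(W)$ meets at least $m/h^3$ walks. It remains to recall that $B_i(W)$ consists of at most $J$ directed paths.
\end{proof}

The rest of this section proves Lemma \ref{lem:pieces}. It suffices to prove it with $O(\delta)$ in place of $\delta$ in the conclusions. Each parameter below depends only on $n$, $\delta$, and earlier parameters. In particular, none depends on $T$.

\paragraph{Step 1: detours to the terminals.}
For given prices, put
\[
\tau(v)=\max\Bigl\{1/C,\ \min_{s\in S}\varrho(v,s)\Bigr\},
\qquad
\mu(a)=\min\{1,\ \ell(a)/\tau(u)\}\quad\text{for an arc $a$ of $G$ with tail $u$}.
\]
Every vertex $v$ on $\cW$ has $\tau(v)\le2$. We claim that for such a vertex there are a walk $P$ in $G$ that passes through $v$ and has terminals as its ends, and a walk $R$ in $\hG$ from the end of $P$ to its start, such that
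\begin{equation}\label{eq:detour}
\ell(P)+\ell(R)\le4\tau(v)\qquad\text{and}\qquad\mu(P)\le6\log_2(4C).
\end{equation}
Moreover, both have $O(n\log n)$ steps, and $R$ uses each port $O(\log n)$ times.

To see this, follow a shortest roundtrip between $v$ and $S$, starting at $v$, until it reaches a terminal or a vertex $v'$ with $\tau(v')\le\tau(v)/2$. In the second case continue in the same way from $v'$. This produces at most $\log_2(4C)$ stretches. Each lies in $G$, since return arcs join terminals, and each has $\mu\le3$. The stretches form the part of $P$ after $v$. The unused parts of the roundtrips lead back to $v$, and the roundtrips have total length at most $2\tau(v)$. The part of $P$ before $v$ is found by following roundtrips backward.

We apply Lemma \ref{lem:prices} to two kinds of tasks.
\begin{itemize}
\item Each step $a$ of $\cW$, with tail $v$, is a task of rate $\mu(a)$. Its options are the pairs $(P,R)$ as above, with flow $P+R$. An option is admissible if it satisfies \eqref{eq:detour}.
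\item Each ordered pair $(s,s')$ of terminals with $\varrho(s,s')<\infty$ is a task of rate
\[
r(s,s')=\frac1{T^2\,(\varrho(s,s')+1/C)}.
\]
Its options are the paths from $s$ to $s'$ in $\hG$. A path is admissible if its length is at most $\varrho(s,s')$.
\end{itemize}
The hypothesis holds with $\alpha=5$. We fix the resulting prices and distributions. By Lemma \ref{lem:ports}, the tasks of the second kind give
\begin{equation}\label{eq:pairs}
\Bigl\|\sum_{s,s'}x_{ss'}(\one_{s'}-\one_s)\Bigr\|=O(\alpha'\log n)
\qquad\text{whenever }0\le x_{ss'}\le\alpha'\,r(s,s').
\end{equation}

Let $p=\delta^2/\log^5n$. Mark each step $a$ of $\cW$ independently with probability $p\mu(a)$, and draw an option for each marked step. Call a port \emph{small} if its capacity is below $\log^3n/\delta$. With positive probability all of the following hold, the first two by Chernoff bounds and the last two by Markov's inequality.
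\begin{itemize}
\item Every subwalk without a marked step has $\mu=O(\log n/p)$.
\item The drawn options use a port of capacity $x$ at most $O(px+\log^2n)$ times.
\item The drawn options have total length $O(p)$.
\item At most $\delta T$ drawn options use a small port.
\end{itemize}
For the last item, note that the expected use of all small ports is $O(p\cdot\log^3n/\delta\cdot T\log n)$. Fix such an outcome. We have $\partial P=-\partial R$ for every option. By Lemma \ref{lem:ports}, the drawn walks $P$ have total overhead $O(\log^3n)$, and those whose option uses no small port have total overhead $O(\delta)$.

Cut at the tail of every marked step, with the drawn walk $P$ as the detour. We call the resulting pieces \emph{strands}. The detours whose option uses a small port will be removed in Step 5. Every strand has terminals as its ends and has $\mu=O(\log n/p)$. All its vertices have $\tau\le8$, by \eqref{eq:detour}. The strands have total length $O(1)$ and total overhead $O(\log^3n)$.

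We call the walks of $\cW$ and the detours \emph{constituents}. The constituents and the strands have the same steps, and each strand is made of parts of at most three constituents.

\paragraph{Step 2: the hierarchies.}
Whenever a constituent leads from $s$ to $t\ne s$, we take a cheapest path $P_{st}$ from $s$ to $t$ in $G$ as its link. We let $\lambda(P_{st})$ be $2\ell(P_{st})$ plus the distance from $t$ to $s$ in $\hG$, rounded up to a multiple of $1/C$. Then distances in $\Gamma$ are at least those in $\hG$, and the sum of $\lambda$ over all constituents is $O(1)$. The algorithm guesses $C$, the pairs $(s,t)$, and the numbers $\lambda(P_{st})$. These are its only guesses.

We sample $q=\Theta(\log n/\delta)$ independent hierarchies, with $J=\lceil\log^2n/\delta\rceil$. From now on, ticks and joints are counted as steps of the strands. A joint of $X$ with tail $v$ is \emph{local} if $\theta(X)<\tau(v)$. By (B3), a step $a$ is a non-local joint with probability $O(\mu(a)\log^2n)$.

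A strand is \emph{bad} for a hierarchy if it has more than $J_1=\log^3n/(p\delta)$ non-local joints, or if the link $P$ of one of its constituents breaks at a scale above $J\lambda(P)$. This has probability $O(\delta)$. The other strands are \emph{good}. With probability at least $1/2$ we have all of the following, and we assume so from now on.
\begin{itemize}
\item Every strand is bad for $O(\delta q)$ hierarchies.
\item In every hierarchy, the sum over all joints of the scales of their cells is at most $\Sigma=O(q\log^3n)$.
\item In every hierarchy, (B4) holds for all strands and constituents.
\end{itemize}
The second item follows from (B3), summed over the $O(\log n)$ scales, and Markov's inequality. In Steps 3 and 4 we work in one hierarchy.

\begin{claim}\label{claim:ticks}
Let $X$ be a cell. If a subwalk of a strand or of a constituent has $x$ joints of $X$ and its ancestors, then it has $O((x+1)\log n)$ ticks of $X$. The good strands have $O((\Sigma+J)\log n/\theta(X))$ ticks of $X$ in total.
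\end{claim}
\begin{proof}
Removing the $x$ joints leaves $x+1$ subwalks. By induction from the root, each meets $X$ in one contiguous stretch, to which (B4) applies.

Now consider a constituent of a good strand. Suppose that it has no joint of $X$ or of an ancestor, and that its link (if it has one) breaks at none of these cells. Whenever the constituent and its link lie in one of these cells, its two ends lie in the same child, and then so does all of it. Hence it has no tick of $X$. There are at most $\Sigma/\theta(X)$ joints of these cells. A link of such a constituent that breaks at one of them has $\lambda\ge\theta(X)/J$, and this holds for only $O(J/\theta(X))$ constituents. The second assertion now follows from the first.
\end{proof}

\paragraph{Step 3: segments and windows.}
Let $J_2=\lceil q\Sigma/\delta\rceil$ and $J_3=J_1+2J_2$. Let $J_4$ be an integer that is a sufficiently large constant times $hJ_3\log^2n$. Apply Lemma \ref{lem:metric} with $\eta=\delta/J_4$.

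Consider a local joint of an open cell $X$, with tail $v$. Since $\theta(X)<\tau(v)\le8$, property (B1) gives a roundtrip of length at most $\theta(X)$ in $\hG$ between the center of $X$ and $v$. It visits no terminal, because $1/C\le\theta(X)<\tau(v)$. So it is a closed walk in $G$, and we can use it as a detour that starts and ends at the center.

Along each good strand, form consecutive groups of $J_2$ local joints of open cells. In every complete group, cut at the joint of smallest scale, with the detour just described. These detours are closed, so their overhead is their length, which is at most $\Sigma/J_2\le\delta/q$. The cuts divide the good strands into subwalks that we call \emph{segments}. Each segment has at most $J_3$ joints of open cells.

The \emph{source} of a segment is the first vertex of its piece. This is either a terminal at which the segment starts, or the center of an open cell. For a position $u$ on the segment, the \emph{feed} $\Phi(u)$ is the part of the piece from the source to $u$.

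Divide each segment into consecutive \emph{windows}, each with exactly $J_4$ ticks of open cells, and a remainder with fewer. By Claim \ref{claim:ticks}, an open cell has $O(J_3\log n)$ ticks on a segment. So a segment has $\poly(\log n/\delta)$ windows. Also, by the choice of $J_4$, every window has ticks of $h$ different open cells $X_1,\ldots,X_h$ of the same depth. These cells are disjoint. Let $X^*$ be the smallest cell that contains the whole segment. It contains every $X_i$, it is open, and the segment has a tick of $X^*$. The \emph{type} of the window consists of $X_1,\ldots,X_h$, the cell $X^*$, and one bit that says which of the two kinds of source the segment has.

We can now fix a number $L=\poly(\log n/\delta)$ with the following properties.
\begin{itemize}
\item There are at most $L$ open cells, and at most $L$ types.
\item A type with cell $X^*$ has at most $L/\theta(X^*)$ windows, by Claim \ref{claim:ticks}.
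\item If we choose one position in each window, then the sum of their feeds has overhead at most $L$.
\end{itemize}

\paragraph{Step 4: cutting every window.}

\begin{claim}\label{claim:serve}
Let $0<\gamma<1$. Among any $m$ windows of one type, we can cut $\Omega(m/(J\log n))$ windows with detours that have total overhead at most $\gamma$, and at most $\gamma T+\poly(L/\gamma)$ distinct endpoints.
\end{claim}
\begin{proof}
We have $\theta(X^*)\le L/m$. If $\theta(X^*)=8$, then $m\le L$, and we cut all the windows exactly. Assume that $\theta(X^*)<8$.

Half of the windows have length $O(1/m)$. Applying Lemma \ref{lem:minor} to them gives a walk $Q$ in $G$ of length $O(L/m)$ that meets $\Omega(m/J)$ windows. For each of these windows fix a meeting point, as a position both on $Q$ and on the window. Sort the sources by their number of such windows, up to a factor of two. We find numbers $k$ and $y$ with $ky=\Omega(m/(J\log n))$, and $k$ sources that have between $y$ and $2y$ such windows each. We keep only the windows of these sources.

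We first describe how to treat a \emph{batch} of $x$ windows, with an integer parameter $B$. If $x<3B$, cut them all exactly. Otherwise, sort their meeting points along $Q$. Call the first $\lfloor x/3\rfloor$ of them \emph{early}, and the last $\lfloor x/3\rfloor$ \emph{late}. Divide the others into at most $B$ consecutive runs of at most $2x/B$ points. Cut each window of a run at its meeting point, where the detour is the part of $Q$ between the first and last points of the run. In both cases we cut at least $x/3$ windows, and the detours have at most $3B$ endpoints.

In the second case the sum of the detours is at most
\[
f=\xi\sum_{u\text{ early}}\ \sum_{u'\text{ late}}Q[u,u'],
\qquad\text{where}\quad
\xi=\frac{2x/B}{\lfloor x/3\rfloor^2}=O\Bigl(\frac1{Bx}\Bigr).
\]
This flow has length $O(xL/(Bm))$. If $u$ and $u'$ have sources $s$ and $s'$, then
\begin{equation}\label{eq:feeds}
\partial Q[u,u']=\partial\Phi(u')-\partial\Phi(u)+(\one_{s'}-\one_s).
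\end{equation}
Each feed appears in $\partial f$ with a coefficient of absolute value $O(1/B)$. So for disjoint batches, the lengths and the feeds together contribute $O(L/B)$ to the overhead. It remains to deal with the last term of \eqref{eq:feeds}. Choose $B=\Theta(L/\gamma)$ so that the contribution above is at most $\gamma/2$.

If $k\le L+\gamma T/(3B)$, we form one batch for each source. The last term vanishes, and there are at most $3Bk\le3BL+\gamma T$ endpoints.

Otherwise there are more sources than open cells, so the sources are terminals, and they lie in $X^*$. We form a single batch of $x\ge ky$ windows, with a parameter $B'\ge B$. The total coefficient of a pair $(s,s')$ is at most
\[
4y^2\xi=O\Bigl(\frac{m}{B'k^2}\Bigr)=O\Bigl(\frac{mB^2}{B'\gamma^2T^2}\Bigr).
\]
By (B1) we have $\varrho(s,s')+1/C\le2\theta(X^*)\le2L/m$, and so $r(s,s')\ge m/(2LT^2)$. By \eqref{eq:pairs}, the last term contributes $O(LB^2\log n/(B'\gamma^2))$. This is at most $\gamma/2$ for some $B'=\poly(L/\gamma)$.
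\end{proof}

After $O(J\log^2n)$ applications of the claim to the uncut windows of a type, all of them are cut. Over all types and hierarchies this makes $O(qLJ\log^2n)$ applications. We let $\gamma$ be $\delta$ divided by this number. Then the detours of Step 4 have total overhead at most $\delta$, and $\delta T+\poly(\log n/\delta)$ endpoints.

\paragraph{Step 5: the final pieces.}
Let $d$ be the average of the $q$ pseudometrics. We apply the cuts of Steps 3 and 4 from all hierarchies to the strands, and we also cut exactly at every visit to an apex of any hierarchy. At each position we keep only one cut, an exact one if the vertex is an apex. The core of a piece consists of the non-apex vertices of the part of the strand that it contains.

For each option of Step 1 that uses a small port, we now make the corresponding cut exact. This deletes the two halves of its detour from the strands, and we discard the cuts on them. Cores can only shrink. The hubs are these at most $\delta T$ cut vertices, the apices, and the endpoints of the detours of Steps 3 and 4.

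Properties (c) and (d) hold by construction. The remaining detours have overhead $O(\delta)$, by monotonicity. For (b), note that a non-empty core is the vertex set of a subwalk that avoids all apices. In a hierarchy for which its strand is good, this subwalk lies in one segment and has at most $2J_4$ ticks of open cells, because every window was cut. So its diameter in that pseudometric is at most $2J_4\eta=2\delta$. The bad hierarchies add $O(\delta)$ to the average. This completes the proof of Lemma \ref{lem:pieces}.

\section{From colored walks to a tour}\label{sec:colors}

We now define the subproblems. Fix a number $N$ of \emph{colors}, and a rational $\kappa>0$.

\begin{definition}[Subproblem]
A \emph{subproblem} $\cP$ consists of multisets $M_0,M_1,\ldots,M_N$ of ordered pairs of vertices, which we view as directed graphs, and sets $U_1,\ldots,U_N$ of \emph{required} vertices. The vertices that occur in the pairs are its \emph{terminals}. A \emph{solution} has, for each pair $(s,t)$ of each $M_i$, a walk from $s$ to $t$ with at least one arc. We say that this walk is in \emph{layer} $i$. For each color $j\in\{1,\ldots,N\}$, every vertex of $U_j$ must be visited in layer $0$ or in layer $j$. The cost of a solution is the total cost of its walks.
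\end{definition}

Thus layer $0$ is shared by all colors. Let $M^j=M_0\cup M_j$. Let $b_j(\cP)$ be the vector of in-degrees minus out-degrees of $M^j$, and let $\bar b(\cP)$ be the average of these $N$ vectors. In the \emph{root subproblem}, $M_0$ is one loop at a site $r$, the other $M_j$ are empty, and every $U_j$ is the set of all sites. It has a solution of cost $\OPT$.

\begin{definition}[Split]
A \emph{split} of $\cP$ consists of one \emph{direct} subproblem, at most four \emph{recursive} subproblems, and \emph{padding} flows $g_1,\ldots,g_N$. We call these subproblems the children of $\cP$. For $M\in\{M_0,M^1,\ldots,M^N\}$, let $\widetilde M$ be the union of the corresponding graphs of the children, together with the vertices of $M$. We require the following.
\begin{enumerate}
\item[(S1)] For each such $M$, every component of $M$ lies in a component of $\widetilde M$, and every component of $\widetilde M$ contains a vertex of $M$.
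\item[(S2)] For each color $j$, we have $\partial g_j=b_j(\cP)+\kappa\bar b(\cP)-\sum_{\cP'}b_j(\cP')$, where $\cP'$ ranges over the children.
\item[(S3)] The set $U_j$ of a child is contained in that of $\cP$, and no vertex is required in two recursive children. For each vertex $v$, and all colors $j$ with $v\in U_j$ except at most one, either $v$ is a vertex of $\widetilde{M^j}$, or $v$ belongs to the set $U_j$ of a child.
\end{enumerate}
\end{definition}

To \emph{solve a subproblem directly}, we take a cheapest path for each pair of $M_0$, and a cheapest flow $x_j$ for each color $j$, subject to the following constraints. The vector $\partial x_j$ equals the in-degrees minus the out-degrees of $M_j$. Moreover, $x_j(\delta^+(X))\ge1$ whenever an arc of $M_j$ leaves $X$, and whenever $X$ meets $U_j$ but contains no vertex of $M_j$. This is a linear program that can be solved in polynomial time. If the subproblem has a solution in which each $U_j$ is visited by layer $j$ alone, then the paths and flows together cost no more than that solution.

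A \emph{plan} for $\cP$ is a tree of splits with root $\cP$, in which every direct child is a leaf, and every leaf is solved directly. Its cost is the total cost of all paths, flows $x_j$, and padding flows.

\begin{lemma}[From plans to circulations]\label{lem:plan}
Consider a plan of depth at most $D$ and cost $\Psi$ for the root subproblem, where $\kappa D\le1$. Let $H$ be the multigraph formed by $r$ and the paths of all leaves. Then $H$ is connected, and we can compute a circulation $y\ge H$ with $c(y-H)=O(\kappa D+1/N)\Psi$, such that $y(\delta^+(X))\ge1-D/N$ for every set $X$ that contains a site but not $r$.
\end{lemma}
\begin{proof}
For a node of the plan, consider the graph formed by the vertices of its $M_0$ and the paths of the leaves below it. By (S1) and induction, every component of $M_0$ lies in a component of this graph, and every component of this graph meets $M_0$. At the root this says that $H$ is connected.

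For an inner node $\nu$, let $f_j^\nu$ be its padding flow $g_j$, and let $m_\nu=(1+\kappa)^{D-\mathrm{depth}(\nu)}$. For a leaf $\nu$, let $f_j^\nu$ be the sum of its paths and its flow $x_j$, and let $m_\nu$ be the value of its parent (or $1$, if it has none). Let $\bar f^\nu$ be the average of $f_j^\nu$ over the colors, and put
\[
y_j=\sum_\nu\bigl(f_j^\nu+(m_\nu-1)\bar f^\nu\bigr),
\qquad
y=\frac1N\sum_jy_j=\sum_\nu m_\nu\bar f^\nu .
\]
By (S2), the sums $\sum_\nu\partial(f^\nu_j-\bar f^\nu)$ and $\sum_\nu m_\nu\partial\bar f^\nu$ both telescope. They vanish, because $b_j=0$ at the root. So every $y_j$ is a circulation. We have $y\ge H$ and $c(y)\le(1+\kappa)^D(c(H)+\Psi/N)$, which gives the bound on the cost.

Let $X$ contain a site $v$ but not $r$, and suppose that $y_j(\delta^+(X))<1$. Then less than one unit of $y_j$ enters $X$ as well. So at no leaf does an arc of $M^j$ enter or leave $X$. By (S1), going up the tree, the same is true at every node. By (S1) again, going down from the root, $X$ avoids the vertices of $M^j$ and $\widetilde{M^j}$ at every node. If $j$ is never the exceptional color of $v$ in (S3), then $v$ belongs to the set $U_j$ of some leaf, which contradicts the constraints on $x_j$. The inner nodes that require $v$ form a path, so $v$ has at most $D$ exceptional colors.
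\end{proof}

The next lemma adapts the path-cycle cover argument of Friggstad, Salavatipour, and Svitkina \cite{FSS}, which builds on \cite{FGM}. The rule for choosing representatives is theirs.

\begin{lemma}[From circulations to tours]\label{lem:rounding}
Let $H$ be a connected multigraph in $G$ that contains $r$. Let $y\ge H$ be a rational circulation with $y(\delta^+(X))\ge1$ for every set $X$ that contains a site but not $r$. Then we can compute in polynomial time a tour of cost at most $(1+\eps)c(y)+O(\log n/\eps)\cdot c(y-H)$.
\end{lemma}
\begin{proof}
We work in the metric closure of $G$. Let $U$ be any set of sites outside $H$. We claim that there is an integral flow $x_U$ on $U\cup V(H)$ with $\partial x_U=-\partial H$ and $c(x_U)\le c(y-H)$, which passes through each vertex of $U$ exactly once and has no loops in $U$. Indeed, $y-H$ becomes a circulation when we identify $V(H)$ to a single vertex, and each vertex of $U$ has connectivity at least $1$ to that vertex. Split off all other vertices by Theorem \ref{thm:splitting}, after clearing denominators. Then undo the identification and delete the loops. At least one unit still passes through each vertex of $U$. A minimum-cost flow with these lower bounds can be chosen integral, and we shortcut its repeated visits.

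Start with $U$ equal to the set of all sites outside $H$, with all labels $0$, and with $x=0$. We perform $k=\lceil(1+1/\eps)\log_2n\rceil$ rounds, and keep $x$ acyclic inside $U$. In each round, add $x_U$ to $x$. Then subtract cycles inside $U$ until none is left, and \emph{buy} them. Consider a component of the cycles bought in this round. Its first vertex in a topological order of the old $x$ can be entered, inside the component, only by an arc of $x_U$. Its last vertex can be left only by such an arc. So these two distinct vertices each lose exactly one unit. Keep the one with the smaller label, and increase its label by one. Remove the other vertices of the component from $U$, and shortcut $x$ around them.

A vertex with label $i$ is connected by bought cycles to at least $2^i$ sites, so labels never exceed $\log_2n$. At the end, at least $k-\log_2n$ units of $x$ pass through each vertex of $U$. Hence $(x+kH)/(k-\log_2n)$ is a circulation that contains $H$, sends at least one unit through each vertex of $U$, and costs at most $(1+\eps)c(y)$. There is an integral circulation inside its support with the same three properties. In it, every vertex of $U$ lies on a cycle, and this cycle meets $H$ because $x$ is acyclic inside $U$. Adding the bought cycles, which cost at most $k\cdot c(y-H)$, gives a connected Eulerian multigraph that contains all sites.
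\end{proof}

\section{Splitting a subproblem}\label{sec:split}

\begin{lemma}[Splitting]\label{lem:split}
Let $0<\beta<1$ and $\kappa=N\beta$. There is a number $T_1=\poly(N\log n/\beta)$ with the following property. Let $\cP$ be a subproblem with $T$ terminals that has a non-empty solution of cost $C\le n^5/2$, and let $w$ be spread. Guessing $\poly(T+T_1)$ bits, we can compute in time $2^{\poly(T_1)}$, with probability $\Omega(1)$, a split of $\cP$ such that:
\begin{enumerate}
\item[(a)] The recursive children have solutions whose total cost, together with the padding and the direct solution of the direct child, is at most $(1+O(N^2\beta))C$.
\item[(b)] For each recursive child there is a set $V'$ with $w(V')\le24/25$ that contains its required vertices. All but $T/200+T_1$ of its terminals are terminals of $\cP$ that lie in $V'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cW$ be the family of all walks of the solution. Let $\delta$ be a small constant times $\beta/\log^3n$, and let $\delta'$ be a small constant times $\delta/(N\log n)$. Apply Lemma \ref{lem:pieces} with $\delta'$. Let $\cW^*$ be the family of all pieces and connectors, each in the layer of the walk that it comes from. Its cost is at most $(1+2\delta')C$.

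\paragraph{The collar.}
Two random vertices from $w$ are at distance more than $1/6$ in $d$ with probability at least $1/5$. Apply Theorem \ref{thm:padded} with $\Delta=1/6$, and with a radius $\Omega(1/\log n)$ for which each ball is split with probability at most $1/100$. Give each part a random label $0$ or $1$. Let $V_i$ be the set of vertices whose ball lies in a part with label $i$. Then $\mathbb{E}[w(V_0)w(V_1)]\ge(1/5-2/100)/4>1/25$. So with constant probability both sets have measure at least $1/25$. Their distance is $\Omega(1/\log n)$.

Let $\psi(v)=d(v,V_0)/\delta'$. The \emph{level} of a piece is the minimum of $\psi$ on its core, or $-\infty$ if the core is empty. The function $\psi$ varies by at most $1$ on a core. Between $0$ and the values of $\psi$ on $V_1$ there are at least $1/\delta$ disjoint intervals of length $2N+3$. One of them contains the values of at most $2\delta T$ terminals of $\cW$, and the levels of pieces of total cost at most $2\delta c(\cW^*)$. We guess this interval, and shift $\psi$ so that it becomes $[0,2N+3)$. Now $\psi\le0$ on $V_0$, and $\psi\ge2N+3$ on $V_1$.

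A \emph{collar piece} is a piece of layer $0$ with level in $[1,2N+1)$. Let $\cE$ be a set of collar pieces that forms a spanning forest of the endpoint graph of all collar pieces. By Lemma \ref{lem:pieces}(d), we have $|\cE|\le e$ for some $e=3\delta T+\poly(N\log n/\beta)$.

Apply Lemma \ref{lem:region} to $\cW^*$ and $\cE$, with $\theta$ a small constant times $\beta/(e\log n)$. It yields parts $Y^-,Z,Y^+$, and $O(e\log^3n/\beta)$ steps between different parts. Cut the pieces exactly at both ends of these steps, and regard the steps themselves as connectors. The other resulting walks are \emph{fragments}. Each fragment lies in one part, and inherits the level of its piece. By the choice of $\delta$, the hubs and the ends of these steps are at most $T/200+T_1$ vertices.

\paragraph{The children.}
All connectors go to the direct child. The fragments in $Y^-$ form one recursive child, and those in $Y^+$ form another. If $w(Z)\le1/2$, then the fragments in $Z$ form a third.

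Suppose that $w(Z)>1/2$. For every collar piece outside $\cE$, we remove its fragments and its steps between parts from layer $0$, and put a copy of them in each of the layers $1,\ldots,N$. For a piece in $\cE$ we do this only between its first and last visits to $Z$, and we leave a copy of that subwalk in layer $0$ as one new connector. We then distribute the fragments in $Z$ among a \emph{left} child and a \emph{right} child, both recursive, and the direct child. The middle column of the following table gives the rule for layer $j\ge1$.
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
child & fragment of layer $j$ & vertex $v\in U_j\cap Z$\\
\hline
left & level $<j$ & $\psi(v)<j$\\
direct & $j\le\text{level}<N+1+j$ & $j+1\le\psi(v)<N+1+j$\\
right & level $\ge N+1+j$ & $\psi(v)\ge N+2+j$\\
\hline
\end{tabular}
\end{center}
A fragment in $Z$ that is still in layer $0$ has level below $1$ or at least $2N+1$. All colors agree on such a level, and the fragment goes left or right accordingly.

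The endpoints of the walks of each child define its graphs $M_i$, and the algorithm guesses them. It then assigns the required vertices. A vertex $v\in U_j$ that belongs to $\widetilde{M^j}$ is not passed on for color $j$. Any other vertex of $U_j$ goes to the child of its part. If its part is $Z$ and $Z$ has been divided, then we use the last column of the table.

\paragraph{Required vertices.}
The table leaves $v$ unassigned only if $\psi(v)$ lies in $[j,j+1)$ or in $[N+1+j,N+2+j)$, which happens for at most one color. Vertices required on the left have $\psi<N$, and those required on the right have $\psi\ge N+3$. This gives (S3).

Suppose that $v$ is passed on for color $j$. By Lemma \ref{lem:pieces}(c), it lies in the core of a piece of layer $0$ or $j$, whose level is in $[\psi(v)-1,\psi(v)]$. Since $v$ is not an end of a step that was cut out of this piece, it lies on one of its fragments. By the table, this fragment, or its copy in layer $j$, goes to the child that requires $v$. So the walks of each child form a solution. In the direct child, $U_j$ is visited by layer $j$ alone.

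For (b), take $V'$ to be the part of the child, or $V\setminus V_1$ for the left child, or $V\setminus V_0$ for the right child. Consider an endpoint of a fragment that is neither a hub nor an end of a step between parts. It is a terminal of $\cP$ in the core of the piece. So it has $\psi<N+1$ if the fragment goes left, and $\psi>0$ if it goes right.

\paragraph{Connectivity.}
Replacing an arc of an endpoint graph by an undirected walk with the same ends preserves (S1). For $M^j$ we have done only this, and added connectors between vertices that were already connected. For $M_0$ we have also deleted the collar pieces outside $\cE$. We may think of this deletion as taking place before the pieces are divided further. It changes no component, because $\cE$ is a spanning forest. So (S1) holds.

\paragraph{Padding and cost.}
The total flow of layers $0$ and $j$ has increased by a flow $f_j$. This flow is at most twice the sum of the detours, plus the new connectors of $\cE$. By Lemma \ref{lem:region}(b), these connectors have overhead $O(e\theta\log n+\delta)$ w.r.t.~$\cW^*$. The same bound holds w.r.t.~$\cW$. Indeed, the sum $F^*$ of $\cW^*$ has $\oh(F^*)\le3$, so an identity $b=\alpha\,\partial F^*-\partial g$ with $c(g)\le2\alpha c(\cW^*)$ implies $\|b\|\le7\alpha$. Hence $\oh(f_j)\le\beta$, if the constants above are small enough.

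By the definition of overhead, there is a flow $g$ with $\partial g=\beta\,\partial F-\partial f_j$ and $c(g)\le2\beta C$. Let $F_0$ be the flow of layer $0$ in $\cW$. Since $N\bar b(\cP)=\partial F+(N-1)\partial F_0$, the flow $g_j=g+\beta(N-1)F_0$ satisfies (S2), and it costs at most $(N+1)\beta C$. The algorithm computes a cheapest flow that satisfies (S2). Thus the padding costs $O(N^2\beta)C$ in total. The collar pieces cost $O(\delta)C$, so all walks of the children cost $(1+O(N\delta))C$. This proves (a).
\end{proof}

\section{The algorithm}\label{sec:algorithm}

It remains to choose the parameters, and to search for a cheap plan.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let
\[
D=2\lceil\log_{25/24}n\rceil+2,\qquad
N=\Bigl\lceil\frac{D\log_2n}{\eps^2}\Bigr\rceil,\qquad
\beta=\frac{\eps}{N^2D},\qquad
\kappa=N\beta.
\]
Let $T_1\ge1$ be given by Lemma \ref{lem:split}, and let $T_0=200T_1$. We compute a plan for a subproblem $\cP$ with $T$ terminals recursively, starting from the root subproblem.

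Suppose first that $\cP$ has at most $100$ required vertices. Cutting a solution exactly at all visits to these vertices gives a split that has only a direct child, with no required vertices. In the notation of Lemma \ref{lem:split}, the flow $\beta(F+(N-1)F_0)$ is a valid padding for every color, so the bound of Lemma \ref{lem:split}(a) holds. We try all possibilities for the graphs of this child, and return the cheapest valid plan.

Otherwise, let $w$ be uniform on the terminals if $T\ge T_0$, and uniform on the required vertices if $T<T_0$. Run Lemma \ref{lem:split} independently $\Theta(\log n)$ times, each time trying all guesses. Keep the outputs that are valid splits and that make the following progress, which Lemma \ref{lem:split}(b) guarantees on success.
\begin{itemize}
\item If $T\ge T_0$, then each recursive child has at most $0.97\,T$ terminals.
\item If $T<T_0$, then each recursive child has at most $1.01\,T_0$ terminals, and at most a $24/25$ fraction of the required vertices.
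\end{itemize}
For each of these splits, solve the direct child directly, and recurse on the others. Return the cheapest plan found, if there is one.

No subproblem has more than $1.01\,T_0$ terminals, and the case $T\ge T_0$ never occurs twice in a row. So the recursion has depth at most $D$. Each call takes time $2^{\poly(\log n/\eps)}$ and makes at most that many recursive calls. This gives the running time.

For the analysis, start with an optimal tour as the solution of the root subproblem. At each node, follow one successful split, with the solutions given by Lemma \ref{lem:split}(a). These solutions always cost at most $(1+O(N^2\beta))^D\,\OPT=(1+O(\eps))\OPT\le n^5/2$. We follow $O(4^D)=n^{O(1)}$ nodes, so with high probability each of them has a successful split. The algorithm then finds a plan of cost $\Psi\le(1+O(\eps))\OPT$.

Apply Lemma \ref{lem:plan}, and divide $y$ by $1-D/N$. Since $\kappa D\le1/N$ and $c(H)\le\Psi$, the resulting circulation satisfies the hypothesis of Lemma \ref{lem:rounding}, with
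\[
c(y-H)=O(D/N)\,\Psi=O(\eps^2/\log n)\,\Psi .
\]
That lemma returns a tour of cost $(1+O(\eps))\Psi=(1+O(\eps))\OPT$. Rescaling $\eps$ by a constant completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Arora} S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. \emph{J. ACM} 45, 1998.
\bibitem{AGKKW} S. Arora, M. Grigni, D. Karger, P. Klein, and A. Woloszyn. A polynomial-time approximation scheme for weighted planar graph TSP. \emph{SODA}, 1998.
\bibitem{AGMOS} A. Asadpour, M. Goemans, A. Madry, S. Oveis Gharan, and A. Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. \emph{SODA}, 2010.
\bibitem{Bartal} Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. \emph{FOCS}, 1996.
\bibitem{BNW} A. Bernstein, D. Nanongkai, and C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. \emph{FOCS}, 2022.
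\bibitem{BLW} G. Borradaile, H. Le, and C. Wulff-Nilsen. Minor-free graphs have light spanners. \emph{FOCS}, 2017.
\bibitem{CKR} G. Calinescu, H. Karloff, and Y. Rabani. Approximation algorithms for the 0-extension problem. \emph{SODA}, 2001.
\bibitem{Cohen} E. Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{J. Comput. Syst. Sci.} 55, 1997.
\bibitem{CLPP} V. Cohen-Addad, H. Le, M. Pilipczuk, and M. Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth with expected multiplicative distortion arbitrarily close to 1. \emph{FOCS}, 2023.
\bibitem{DHK05} E. Demaine, M. Hajiaghayi, and K. Kawarabayashi. Algorithmic graph minor theory: decomposition, approximation, and coloring. \emph{FOCS}, 2005.
\bibitem{DHK11} E. Demaine, M. Hajiaghayi, and K. Kawarabayashi. Contraction decomposition in $H$-minor-free graphs and algorithmic applications. \emph{STOC}, 2011.
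\bibitem{ES} J. Erickson and A. Sidiropoulos. A near-optimal approximation algorithm for Asymmetric TSP on embedded graphs. arXiv:1304.1810, 2013.
\bibitem{Fineman} J. Fineman. Nearly work-efficient parallel algorithm for digraph reachability. \emph{STOC}, 2018.
\bibitem{Frank} A. Frank. On connectivity properties of Eulerian digraphs. \emph{Ann. Discrete Math.} 41, 1989.
\bibitem{FGM} A. Frieze, G. Galbiati, and F. Maffioli. On the worst-case performance of some algorithms for the asymmetric traveling salesman problem. \emph{Networks} 12, 1982.
\bibitem{FSS} Z. Friggstad, M. Salavatipour, and Z. Svitkina. Asymmetric traveling salesman path and directed latency problems. \emph{SODA}, 2010. arXiv:0907.0726.
\bibitem{Grigni} M. Grigni. Approximate TSP in graphs with forbidden minors. \emph{ICALP}, 2000.
\bibitem{GS} M. Grigni and P. Sissokho. Light spanners and approximate TSP in weighted graphs with forbidden minors. \emph{SODA}, 2002.
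\bibitem{HY} M. Hajiaghayi and C. Yun. A common improved bound for Asymmetric TSP and Path TSP. arXiv:2611.18498, 2026.
\bibitem{Jackson} B. Jackson. Some remarks on arc-connectivity, vertex splitting, and orientation in graphs and digraphs. \emph{J. Graph Theory} 12, 1988.
\bibitem{KLS} M. Karpinski, M. Lampis, and R. Schmied. New inapproximability bounds for TSP. \emph{J. Comput. Syst. Sci.} 81, 2015.
\bibitem{Le} H. Le. A PTAS for subset TSP in minor-free graphs. \emph{SODA}, 2020.
\bibitem{MSS} D. Marx, A. Salmasi, and A. Sidiropoulos. Constant-factor approximations for asymmetric TSP on nearly-embeddable graphs. \emph{APPROX}, 2016.
\bibitem{OAI} OpenAI. A polynomial-time construction of strong thin trees. Preprint, \url{github.com/openai/math}, 2026.
\bibitem{OS} S. Oveis Gharan and A. Saberi. The asymmetric traveling salesman problem on graphs with bounded genus. \emph{SODA}, 2011.
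\bibitem{Racke} H. R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. \emph{STOC}, 2008.
\bibitem{STV} O. Svensson, J. Tarnawski, and L. V\'egh. A constant-factor approximation algorithm for the asymmetric traveling salesman problem. \emph{J. ACM} 67, 2020.
\bibitem{Thorup} M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J. ACM} 51, 2004.
\bibitem{TV} V. Traub and J. Vygen. An improved approximation algorithm for the asymmetric traveling salesman problem. \emph{SIAM J. Comput.} 51, 2022.
\bibitem{Vygen} J. Vygen. Better approximation guarantee for Asymmetric TSP. arXiv:2603.14334, 2026.
\end{thebibliography}

\end{document}
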